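\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ex}{\mathbb E}

\title{Small independence number with an independent triple\\ in every seven vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct $N$-vertex graphs with independence number $O(N^{1/2-1/386}\log^2N)$ in which every seven vertices contain an independent set of size three. Together with a theorem of Buci\'c and Sudakov, this proves a conjecture of Erd\H os and Hajnal. The same graphs answer a question of Erd\H os, Faudree, Rousseau, and Schelp in the negative: a graph in which any $k\ge2$ vertices span at most $2k-3$ edges need not be Ramsey size linear.
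\end{abstract}

\section{Introduction}

How small can the independence number of an $N$-vertex graph be if every seven of its vertices contain an independent triple? We denote the minimum by $h(N)$. The question is due to Erd\H os and Hajnal (see \cite{Erdos} and \cite[Problem 813]{Bloom}), and belongs to a family of local-to-global problems also studied by Linial and Rabinovich \cite{LR}.

Every triangle-free graph has this property, and every graph with this property becomes $K_4$-free after deleting at most four vertices. The classical bounds on $r(3,n)$ and $r(4,n)$ therefore give
\begin{equation}\label{eq:old}
N^{1/3-o(1)}\le h(N)\le N^{1/2+o(1)}.
\end{equation}
Erd\H os and Hajnal conjectured that both exponents in \eqref{eq:old} can be improved. Buci\'c and Sudakov \cite{BS} improved the first. To our knowledge, the second has not been improved before.

The same barrier appears in a question of Erd\H os, Faudree, Rousseau, and Schelp \cite{EFRS}. A graph $H$ is \emph{Ramsey size linear} if $r(H,F)=O(e(F))$ over all graphs $F$ without isolated vertices. In particular, this requires $r(H,K_n)=O(n^2)$. They showed that this fails if some $k\ge3$ vertices of $H$ span at least $2k-2$ edges, and asked whether that is the only obstruction (see also \cite[Problem 566]{Bloom}). Brada\v c, Gishboliner, and Sudakov \cite{BGS} gave a positive answer for several families of graphs.

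In this paper, we settle both questions with one construction. One step of its analysis uses a weighted form of the inequality between consecutive clique counts that Post \cite{Post} used to count cliques in graphs with small independence number.

\subsection{Main Results}

We first record the half of the Erd\H os--Hajnal conjecture that was already known.

\begin{theorem}[Buci\'c--Sudakov]\label{thm:BS}
We have $h(N)\ge N^{5/12-o(1)}$.
\end{theorem}

In particular, the $K_4$-free graphs with independence number $N^{1/3+o(1)}$ from \cite{MV,Bradac} do not have the seven-vertex property. A second subgraph has to be excluded. A \emph{diamond} is a $K_4$ with one edge removed, and the ends of the missing edge are its \emph{tips}. The \emph{Moser spindle} $H_7$ consists of two diamonds sharing one tip, the \emph{hub}, together with an edge joining the other two tips.

\begin{theorem}\label{thm:main}
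For every $N\ge2$, there is an $N$-vertex graph with no copy of $K_4$ or $H_7$ whose independence number is $O(N^{96/193}\log^2N)$.
\end{theorem}

Since $96/193=1/2-1/386$, this yields the other half of the conjecture.

\begin{theorem}\label{thm:EH}
We have $h(N)=O(N^{1/2-1/386}\log^2N)$.
\end{theorem}

It also shows that the edge count is not the only obstruction to being Ramsey size linear.

\begin{theorem}\label{thm:size}
Any $k\ge2$ vertices of $H_7$ span at most $2k-3$ edges, but $r(H_7,K_n)\ge n^{2.01}$ for all sufficiently large $n$. In particular, $H_7$ is not Ramsey size linear.
\end{theorem}

\subsection{Warm-up: counting inside neighborhoods}\label{sec:warmup}

Post's method is to apply Tur\'an's theorem inside each common neighborhood and add up the results by convexity. We need a version with weights, since our graphs are blow-ups.

\begin{lemma}\label{lem:turan}
Let $J_1,\dots,J_r$ be vertex-disjoint graphs, each with independence number at most $a$. Give their vertices integer weights $0\le f(x)\le B$ with total $W$, where $B\ge1$. Then
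\[
\sum_{i=1}^r\sum_{xy\in E(J_i)}f(x)f(y)\ge\frac W2\Big(\frac W{ra}-B\Big).
\]
\end{lemma}

\begin{proof}
Let $W_i$ be the weight of $J_i$, and blow up each vertex $x$ into a clique of size $f(x)$. This does not increase the independence number, so by Tur\'an's theorem the blow-up of $J_i$ has at least $W_i^2/(2a)-W_i/2$ edges. At most $W_i(B-1)/2$ of them lie inside the cliques. Now sum over $i$ and use $\sum W_i^2\ge W^2/r$.
\end{proof}

Let $m_k$ be the number of labeled $k$-cliques in a graph with independence number at most $n$. Taking unit weights, and the common neighborhoods of the $(k-1)$-cliques as the graphs $J_i$, recovers Post's inequality
\begin{equation}\label{eq:ratio}
\frac{m_{k+1}}{m_k}\ge\frac1n\cdot\frac{m_k}{m_{k-1}}-1.
\end{equation}

The rest of this subsection is motivation only. If $N=n^{2+\varepsilon}$, then \eqref{eq:ratio} shows that the average degree is at least about $n^{1+\varepsilon}$ and that an average edge lies in at least about $n^\varepsilon$ triangles. So an average vertex $v$ is a tip of at least about $n^{1+3\varepsilon}$ diamonds. To avoid $H_7$, the tips opposite $v$ must be essentially independent, so there can only be about $n$ of them. We therefore need two things at once: neighborhoods without large independent sets, and diamonds which share their tips very often.

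An orthogonality graph $K$ on subspaces has both features, although its own independence number is far too large. We pack many copies of $K$ at random, blow up the result, and superimpose two such blow-ups. We then delete edges to destroy the triangles that use both. The superposition and this deletion rule are due to Hefty, Horn, King, and Pfender \cite{HHKP}. Campos, Jenssen, Michelen, Pfender, and Sahasrabudhe \cite{CJMPS} used superimposed blow-ups to gain a polynomial factor for odd cycles.

In \cite{HHKP}, the deletion makes every neighborhood independent, which limits $N$ to about $n^2$. Here a neighborhood keeps the edges it inherits from $K$. Lemma~\ref{lem:turan} shows that each large subset of a neighborhood has too many of these edges for the deletions to remove them all. Supersaturation plays a similar role in Post's sparsified blow-up for $4$-cliques \cite{Post}.

\section{Proofs of the main results}

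We begin by reducing everything to Theorem~\ref{thm:main}. The connection between $h(N)$ and $H_7$ goes back to \cite{BS}; we include a proof of the part we need.

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
It suffices to show that a $K_4$-free graph on seven vertices with no independent triple contains $H_7$. Its complement is triangle-free; extend the complement to a maximal triangle-free graph $J$ on the same vertices. Then $J$ has diameter at most $2$ and no independent set of size $4$, so its maximum degree is at most $3$.

By parity, some vertex $v$ has degree at most $2$ in $J$. All seven vertices are within distance $2$ of $v$. Hence $v$ has exactly two neighbors $u,w$, and these have disjoint pairs of further neighbors, $\{c,d\}$ and $\{a,b\}$ respectively. The non-edges of $J$ then contain a diamond on $\{v,a,b,u\}$ with tips $v,u$, a diamond on $\{v,c,d,w\}$ with tips $v,w$, and the pair $uw$. This is a copy of $H_7$.
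\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
The Ramsey bound follows from Theorem~\ref{thm:main}, as $2.01\cdot96<193$. The edge bound is clear for a set inside one diamond. Otherwise, let a $k$-set meet the diamonds in $k_1$ and $k_2$ vertices. If it contains the hub, then $k_1+k_2=k+1$ and it spans at most $(2k_1-3)+(2k_2-3)+1=2k-3$ edges. If not, then $k_1+k_2=k$ and it spans at most $(2k_1-2)+(2k_2-2)+1=2k-3$ edges.
\end{proof}

From now on $q$ is a large prime, and all asymptotic notation refers to $q\to\infty$.

\subsection{The subspace graph}

Equip $\mathbb F_q^{10}$ with the standard bilinear form. Let $K$ be the graph whose vertices are the $3$-dimensional subspaces $U$ with $U\cap U^\perp=0$, two of them being adjacent if they are orthogonal. Representations of graphs by subspaces in this way are familiar from the fractional Haemers bound (see \cite{BC}). Call two vertices \emph{close} if their intersection has dimension at least $2$. In particular, each vertex is close to itself.

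\begin{lemma}\label{lem:K}
The graph $K$ has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It has $L=(1+o(1))q^{21}$ vertices. Each vertex has degree $(1+o(1))q^{12}$ and is close to $O(q^9)$ vertices. Each edge lies in $O(q^3)$ triangles.
\item It is $K_4$-free, and any two common neighbors of the ends of an edge are close.
\item Two vertices which are close to a common vertex are not adjacent.
\item The neighborhood of each vertex has independence number $O(q^{11.5})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-degenerate space of fixed dimension $d\ge3$ has $(1+o(1))q^{3(d-3)}$ subspaces of dimension $3$. Almost all of them are non-degenerate: the Gram determinant of three vectors is a nonzero polynomial of degree $6$, so it vanishes on at most a $6/q$ fraction of triples. Taking $d=10$ and $d=7$ gives the order and the degrees. A vertex has $O(q^2)$ subspaces of dimension $2$, and each lies in $O(q^7)$ subspaces of dimension $3$. This bounds the number of close vertices.

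The sum of pairwise adjacent vertices is direct, so $K$ is $K_4$-free. The common neighbors of an edge $AA'$ lie in the $4$-dimensional space $(A+A')^\perp$, so there are $O(q^3)$ of them and any two are close. This proves (a) and (b). For (c), two vertices close to $V$ share a nonzero vector of $V$, whereas adjacent vertices intersect trivially.

For (d), fix a vertex $U$. Let $R$ be the $0/1$ matrix of the orthogonality relation on all $3$-dimensional subspaces of the $7$-dimensional space $U^\perp$. Write $[j]=(q^j-1)/(q-1)$. The rows of $R$ sum to $[4]$, and $R^2=[4]I+\Gamma$, where $\Gamma$ is the adjacency matrix of the Grassmann graph, in which two subspaces are adjacent if they meet in dimension $2$. By \cite[Theorem 9.3.3]{BCN}, the eigenvalues of $\Gamma$ are
\[
q^{j+1}[3-j][4-j]-[j]\qquad(0\le j\le3),
\]
and the one with $j=0$ is simple. The others are $O(q^5)$, so $R$ has norm $O(q^{2.5})$ on vectors orthogonal to the constants. An independent set $T$ in the neighborhood of $U$ therefore satisfies
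\[
0=\mathbf 1_T^{\mathsf T}R\,\mathbf 1_T\ge(1-o(1))q^{-9}|T|^2-O(q^{2.5})|T|,
\]
which gives $|T|=O(q^{11.5})$.
\end{proof}

\subsection{The construction}

Set
\[
M=q^{73},\qquad m=q^{65},\qquad N=\lfloor q^{96.5}\rfloor,\qquad n=\lceil q^{48}\log^2q\rceil,\qquad s=\lceil n/200\rceil,\qquad t=10^6.
\]
For each \emph{color} $i\in\{1,2\}$, take a set $X_i$ of $M$ \emph{labels}, with $X_1\cap X_2=\emptyset$. We make the following choices independently and uniformly at random.
\begin{itemize}
\item For each $i$, choose $m$ injections $V(K)\to X_i$, called the \emph{blocks} of color $i$.
\item Give each of $N$ \emph{vertices} $v$ two labels, $v_1\in X_1$ and $v_2\in X_2$.
\end{itemize}
Blocks with different indices count as different, and we also use a block's name for its image. A given block contains $k$ given labels with probability at most $(L/M)^k$, where $L/M=(1+o(1))q^{-52}$.

Two labels are \emph{adjacent} or \emph{close} in a block if their preimages are. For a label $z$, let $A(z)$ be the set of labels adjacent to $z$ in some block. Let $D(z)$ consist of $z$ and the labels close to $z$ in some block. Put $C(z)=A(z)\cup D(z)$, and write $D(Z)=\bigcup_{z\in Z}D(z)$ for a set $Z$ of labels.

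\begin{definition}
A \emph{candidate} of color $i$ is a pair $(uw,b)$, where $u,w$ are vertices and $b$ is a block in which $u_i$ and $w_i$ are adjacent. It lies \emph{above} a label $z$ if $u_i$ and $w_i$ are both adjacent to $z$ in $b$. With $j=3-i$, it is \emph{obstructed} if one of the following holds.
\begin{enumerate}[label=(O\arabic*)]
\item There are blocks $b',b''\ne b$, possibly equal, with $u_i\in b'$, $w_i\in b''$ and $b'\cap b''\ne\emptyset$.
\item We have $u_j,w_j\in C(z)$ for some $z\in X_j$. We say that this obstruction \emph{passes through} $z$.
\item After possibly exchanging $u$ and $w$, some vertex $v\notin\{u,w\}$ has $v_i\in D(u_i)$ and $v_j\in D(w_j)$.
\end{enumerate}
A label $z$ is \emph{bad} if it lies in two blocks that have a second label in common, or if more than $q^{71}$ obstructed candidates lie above it. Otherwise it is \emph{good}.
\end{definition}

The graph $G$ is defined on the vertices whose two labels are both good. A candidate on two such vertices \emph{survives} if it has no obstruction, except possibly obstructions (O2) passing through bad labels. The edges of $G$ are the pairs with a surviving candidate. For each edge we fix one surviving candidate, which gives the edge a color and a block.

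\begin{lemma}\label{lem:free}
The graph $G$ contains neither $K_4$ nor $H_7$.
\end{lemma}

\begin{proof}
In a triangle $uvw$, two edges have the same color, say $uv$ and $vw$ have color $j$. Then $u_j,w_j\in C(v_j)$ and $v_j$ is good, so $uw$ also has color $j$ by (O2). By (O1), no edge of the triangle has a block different from those of both other edges. So all three edges have the same block.

It follows that all edges of a $K_4$ or of a diamond have the same block. By Lemma~\ref{lem:K}(b), there is no $K_4$, and the labels of the tips of a diamond are close in its block.

Suppose that there is a copy of $H_7$ with hub $v$ and other tips $u,w$. Let the edge $uw$ have color $i$ and block $b$, and put $j=3-i$. If the two diamonds have different colors, then (O3) applies to $uw$. If both have color $j$, then $u_j,w_j\in D(v_j)$, so (O2) applies through the good label $v_j$.

So both diamonds have color $i$. Let $b'$ and $b''$ be the blocks of the diamonds containing $u$ and $w$, respectively. Both contain $v_i$, so by (O1) one of them is $b$, say $b'=b$. Then $v_i$ and $w_i$ lie in both $b$ and $b''$. As $w_i$ is good, either $v_i=w_i$ or $b''=b$. In both cases $u_i$ and $w_i$ are close to $v_i$ in $b$. They are also adjacent in $b$, contradicting Lemma~\ref{lem:K}(c).
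\end{proof}

Next we collect the typical properties of the random choices.

\begin{lemma}\label{lem:typical}
With probability $1-o(1)$, the following hold.
\begin{enumerate}[label=\textup{(P\arabic*)}]
\item Every label lies in at most $2q^{13}$ blocks and is carried by at most $2q^{23.5}$ vertices.
\item For any $n$ vertices, there is a color in which $s$ of them have distinct labels.
\item Let $Z_1\subseteq X_1$ and $Z_2\subseteq X_2$ have size at most $t$, and let $i\in\{1,2\}$. Then there are at most $30t$ objects of each of the following kinds:
\begin{itemize}
\item blocks containing two labels of $Z_i$;
\item labels outside $Z_i$ which lie in two different blocks that meet $Z_i$;
\item vertices $v$ with $v_1\in D(Z_1)$ and $v_2\in D(Z_2)$.
\end{itemize}
\item The graph $G$ has at least $N/2$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (P1) follows from Chernoff's bound, since the means are $(1+o(1))q^{13}$ and $(1+o(1))q^{23.5}$. Let $\mathcal B$ be the event that every label lies in at most $2q^{13}$ blocks. On $\mathcal B$, every label $z$ satisfies
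\begin{equation}\label{eq:sizes}
|D(z)|=O(q^{22})\qquad\text{and}\qquad|C(z)|=O(q^{25}).
\end{equation}

If (P2) fails, then some $n$ vertices have all their labels in two sets of size $s$. Since $M^{2s}\le q^n$, this has probability at most
\[
M^{2s}\binom Nn\Big(\frac sM\Big)^{2n}\le\Big(\frac{eqNn}{M^2}\Big)^n=\big(q^{-1/2+o(1)}\big)^n.
\]

For (P3), put $k=30t$. There are $O(M^t)$ choices for each $Z_i$. The probability of finding $k$ objects of the first kind is
\[
O\big(M^t(mL^2/M^2)^k\big)=O(q^{73t-39k}).
\]
For the second kind, choose $k$ labels and two blocks for each. Suppose that this uses $\ell\le2k$ different blocks; there are $O(1)$ possible incidence patterns. Each block must contain its assigned labels and also a label of $Z_i$. The probability for a given $\ell$ is therefore
\[
O\big(M^{t+k}m^\ell(L/M)^{2k+\ell}\big)=O(q^{73t-31k+13\ell})=O(q^{73t-5k}).
\]
For the third kind, fix blocks satisfying $\mathcal B$ and expose the labels of the vertices. By \eqref{eq:sizes}, the probability is
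\[
O\big(M^{2t}(Nq^{44}/M^2)^k\big)=O(q^{146t-5.5k}).
\]
All three bounds are $o(1)$.

For (P4), fix a label $z\in X_i$. The probability that it lies in two blocks with a second common label is at most $m^2M(L/M)^4=O(q^{-5})$. By Lemma~\ref{lem:K}(a), the expected number of candidates above $z$ is
\[
O\big(N^2m\cdot(L/M)\cdot q^{15}/M^2\big)=O(q^{75}).
\]
Condition on a block $b$ and on labels $u_i,w_i$ which make $(uw,b)$ such a candidate. If (O1) holds, then either another block contains both $u_i$ and $w_i$, or $b'\ne b''$ share a third label. So (O1) has probability at most
\[
m(L/M)^2+m^2M(L/M)^4=O(q^{-5}).
\]
Exposing all blocks before the remaining labels and using \eqref{eq:sizes}, we see that (O2) and $\mathcal B$ both hold with probability $O(Mq^{50}/M^2)=O(q^{-23})$. Similarly, (O3) and $\mathcal B$ both hold with probability $O(Nq^{44}/M^2)=O(q^{-5.5})$.

Thus the number of obstructed candidates above $z$, counted only when $\mathcal B$ holds, has expectation $O(q^{70})$. By Markov's inequality, $\PP[z\text{ is bad and }\mathcal B\text{ holds}]=O(1/q)$. So with probability $1-o(1)$ there are at most $M/\sqrt q$ bad labels, and by (P1) only $o(N)$ vertices carry one.
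\end{proof}

\subsection{Independent sets}

By (O2), a set of vertices whose labels lie in $C(z)$, for a good label $z$, spans no edges of the other color. There can be about $q^{48.5}$ such vertices, which is much more than $n$. The next lemma shows that the edges above $z$ make up for this. It is the source of the polynomial gain.

\begin{lemma}\label{lem:nbhd}
There is an absolute constant $c$ such that the following holds whenever \textup{(P1)} does. If $z$ is a good label and $S$ is independent in $G$, then at most $cq^{48}$ vertices of $S$ have a label in $C(z)$.
\end{lemma}

\begin{proof}
By (P1) and \eqref{eq:sizes}, only $O(q^{45.5})$ vertices have a label in $D(z)$, so it suffices to consider $A(z)$. For each block $b$ containing $z$, let $J_b$ be a separate copy of the neighborhood of $z$ in $b$. Weight each label by the number of vertices of $S$ that carry it. The total weight $W$ is at least the number of vertices of $S$ with a label in $A(z)$.

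We apply Lemma~\ref{lem:turan} with $r\le2q^{13}$, $B=2q^{23.5}$ and $a=O(q^{11.5})$, the last by Lemma~\ref{lem:K}(d). Its left side is the number of candidates above $z$ with both vertices in $S$. If $W\ge\max(2raB,q^{48})$, then there are at least $WB/2\ge q^{71.5}$ such candidates. Since $z$ is good, one of them is unobstructed, and it gives an edge of $G$ inside $S$. Hence $W<\max(2raB,q^{48})=O(q^{48})$.
\end{proof}

It remains to rule out the sets which are not concentrated in any $C(z)$. Let $S$ be a set of $s$ vertices with distinct labels of color $1$. Call $z\in X_2$ \emph{light} if at most $cq^{48}$ vertices of $S$ have a label in $C(z)$. This depends only on $S$, the labels of the vertices, and the blocks of color $2$.

\begin{definition}
Let $I$ be a set of blocks of color $1$. A pair $uw$ in $S$ is \emph{closed by $I$} if one of the following holds.
\begin{enumerate}[label=(C\arabic*)]
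\item There are intersecting blocks $b',b''\in I$, possibly equal, with $u_1\in b'$ and $w_1\in b''$.
\item We have $u_2,w_2\in C(z)$ for some light $z$.
\item After possibly exchanging $u$ and $w$, there is a vertex $v$ with $v_2\in D(w_2)$ such that $v_1$ equals $u_1$ or is close to $u_1$ in a block of $I$.
\end{enumerate}
\end{definition}

Enlarging $I$ can only close more pairs.

\begin{lemma}\label{lem:closed}
If \textup{(P1)} and \textup{(P3)} hold, then the set of all blocks of color $1$ closes at most $\frac1{500}\binom s2$ pairs of $S$.
\end{lemma}

\begin{proof}
Assign to each closed pair $uw$ a \emph{witness} $\omega$, using the first of the following rules that applies. Each witness comes with a set $S_\omega\subseteq S$ containing $u$ and $w$, whose size we bound using (P1). Witnesses from different rules count as different.
\begin{enumerate}
\item If a block contains $u_1$ and $w_1$, take such a block. Let $S_\omega$ be the vertices with a label in it, so $|S_\omega|\le L$.
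\item If (C1) holds, take a label $z\in b'\cap b''$. Let $S_\omega$ be the vertices with a label that shares a block with $z$, so $|S_\omega|=O(q^{34})$.
\item If $u_2=w_2$, take this label. Let $S_\omega$ be the vertices carrying it, so $|S_\omega|=O(q^{23.5})$.
\item If a block contains $u_2$ and $w_2$, take such a block. Let $S_\omega$ be the vertices with a label in it, so $|S_\omega|=O(q^{44.5})$.
\item If (C2) holds, take the light label $z$. Let $S_\omega$ be the vertices with a label in $C(z)$, so $|S_\omega|\le cq^{48}$.
\item If (C3) holds, take the vertex $v$. Let $S_\omega$ be the vertices with a label in $D(v_1)\cup D(v_2)$, so $|S_\omega|=O(q^{45.5})$.
\end{enumerate}
In every case $|S_\omega|=O(q^{48})=o(s)$.

Let $T\subseteq S$ have size $t$, and let $Z_1,Z_2$ be its sets of labels. Consider the witnesses of pairs in $T$. Under rule 2 or rule 5, the witness lies in two different blocks that meet $Z_1$ or $Z_2$, respectively, since otherwise an earlier rule would apply. So by (P3), the six rules give at most $30t$, $31t$, $t$, $30t$, $31t$ and $30t$ different witnesses. The total is less than $160t$.

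Now choose $T$ uniformly at random. Call a closed pair $uw$ with witness $\omega$ \emph{isolated} if $S_\omega\cap T=\{u,w\}$. Since $|S_\omega|=o(s)$, each closed pair is isolated with probability at least $\frac12\binom t2/\binom s2$. Isolated pairs have different witnesses, so there are always fewer than $160t$ of them. Taking expectations, the number of closed pairs is at most $\frac{640}{t-1}\binom s2\le\frac1{500}\binom s2$.
\end{proof}

\begin{lemma}\label{lem:indep}
With probability $1-o(1)$, the graph $G$ has no independent set of size $n$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:typical} and symmetry between the colors, it suffices to bound the probability that (P1) and (P3) hold and $G$ has an independent $s$-set with distinct labels of color $1$. Condition on the labels of all vertices and on the blocks of color $2$, assuming that they satisfy their part of (P1). Fix a set $S$ of $s$ vertices with distinct labels of color $1$. In the rest of the proof, ``block'' means block of color $1$.

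Two given labels are adjacent in a given block with probability $p=e(K)/\binom M2=(1+o(1))q^{-113}$. Put
\[
\mu=mp\binom s2=\Theta(n\log^2q).
\]
A block \emph{hits} $S$ if it has a candidate inside $S$. The number $\xi$ of such candidates in one block satisfies $\Ex\xi=p\binom s2=q^{-17+o(1)}$ and
\[
\Ex\binom\xi2=O\big(q^{45}(s/M)^3+q^{66}(s/M)^4\big)=o(\Ex\xi).
\]
So each block hits $S$ with probability $(1-o(1))\mu/m$. By Chernoff's bound, at least $\mu/2$ blocks hit $S$, except with probability $e^{-\Omega(\mu)}$.

Let $I$ be a set of blocks and $b\notin I$. Say that $b$ is \emph{spoiled by $I$} if it has a candidate $(uw,b)$ inside $S$ such that either $uw$ is closed by $I$, or
\begin{equation}\label{eq:self}
\text{some vertex $v$ has $v_2\in D(w_2)$, while $v_1\ne u_1$ is close to $u_1$ in $b$,}
\end{equation}
after possibly exchanging $u$ and $w$.

Suppose that (P1) and (P3) hold and $S$ is independent in $G$. By Lemma~\ref{lem:nbhd}, every good label in $X_2$ is light. No candidate inside $S$ survives. Comparing (O1)--(O3) with (C1)--(C3) and \eqref{eq:self}, we see that every block which hits $S$ is spoiled by a set of at most two other blocks. In view of Lemma~\ref{lem:closed}, it is therefore enough to bound the probability of the event $\mathcal F$ that
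\begin{itemize}
\item at least $\mu/2$ blocks hit $S$,
\item each of them is spoiled by a set of at most two other blocks, and
\item the set of all blocks closes at most $\frac1{500}\binom s2$ pairs.
\end{itemize}

We separate the spoiled blocks from those that spoil them by a random splitting. Put each of the $m$ blocks into $I$ independently with probability $1/2$. Let $Y$ be the number of blocks outside $I$ that are spoiled by $I$. Fix an outcome in $\mathcal F$ in which $g\ge\mu/2$ blocks hit $S$. Over the choice of $I$, we have $\Ex Y\ge g/8$ and $Y\le g$, so $Y\ge g/16$ with probability at least $1/16$. Hence
\begin{equation}\label{eq:split}
\PP[\mathcal F]\le16\,\PP\Big[Y\ge\frac\mu{32}\text{ and $I$ closes at most }\frac1{500}\binom s2\text{ pairs}\Big].
\end{equation}

Now condition on $I$ and the blocks in it, assuming that they close at most $\frac1{500}\binom s2$ pairs. The remaining blocks are independent. Suppose that $u_1,w_1$ are adjacent in one of them, $b$, and condition on their preimages. Each of the $O(q^9)$ other labels close to $u_1$ in $b$ is then uniform among the remaining $M-2$ labels. Only $O(q^{45.5})$ vertices $v$ have $v_2\in D(w_2)$, so \eqref{eq:self} has conditional probability $O(q^{9+45.5-73})=o(1)$.

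Thus each block outside $I$ is spoiled with probability at most $(\frac1{500}+o(1))p\binom s2$. So $Y$ is a sum of independent indicators with mean at most $\mu/250$, and
\[
\PP[Y\ge\mu/32]\le(32e/250)^{\mu/32}\le2^{-\mu/32}.
\]
By \eqref{eq:split}, we have $\PP[\mathcal F]=e^{-\Omega(\mu)}$. There are at most $N^s=e^{O(n\log q)}=e^{o(\mu)}$ choices of $S$, and a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:free}, \ref{lem:typical} and~\ref{lem:indep}, for every large prime $q$ there is a graph on at least $q^{96.5}/3$ vertices with no $K_4$, no $H_7$, and independence number $O(q^{48}\log^2q)$. Given a large target order $N'$, Bertrand's postulate provides a prime $q$ with $3N'\le q^{96.5}=O(N')$. Any induced subgraph on $N'$ vertices is as required, since $48/96.5=96/193$. Small values of $N'$ are absorbed by the implied constant.
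\end{proof}

\section{Concluding Remarks}

Theorems~\ref{thm:BS} and~\ref{thm:EH} show that neither exponent in \eqref{eq:old} is correct, but they do not determine the right one. We have not optimized the parameters. The gain is the factor $q^{1/2}$ from Lemma~\ref{lem:K}(d). It is small in terms of $n$ because the blocks must be small enough for a typical edge to lie in no triangle formed by three different blocks. A smaller graph with the properties of $K$ should give a better exponent.

\begin{problem}
Does $\log h(N)/\log N$ converge, and if so, to which value in $[5/12,\,96/193]$?
\end{problem}

The proof of Theorem~\ref{thm:size} relies on $H_7$ having chromatic number $4$, since a large blow-up of a triangle contains every fixed $3$-colorable graph. In particular, it says nothing about $K_{3,3}$ or about $K_4$ with one edge subdivided, two of the cases raised in \cite{EFRS}.

\begin{problem}
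Is there a $3$-colorable graph $H$, in which any $k\ge2$ vertices span at most $2k-3$ edges, such that $r(H,K_n)\ge n^{2+\varepsilon}$ for some $\varepsilon>0$ and all large $n$?
\end{problem}

\end{document}
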